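\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\fka}{\mathfrak{a}}
\newcommand{\fkb}{\mathfrak{b}}
\newcommand{\fkg}{\mathfrak{g}}
\newcommand{\fkm}{\mathfrak{m}}
\newcommand{\fkp}{\mathfrak{p}}
\newcommand{\fks}{\mathfrak{s}}
\newcommand{\fkP}{\mathfrak{P}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\trd}{trd}
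\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\red}{red}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Supersingular primes for Shimura curves]{On the number of supersingular primes for Shimura curves over a general totally real field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a non-CM algebraic point of a Shimura curve over a totally real field $F$ has supersingular reduction above at most $O(x^{3/4})$ places of $F$ of norm $\leq x$. The bound is unconditional, and it is uniform in the degree and the height of the point. It extends the theorem of Elkies and Murty for elliptic curves to all Shimura curves. In particular, it gives a power saving for Mumford's abelian fourfolds and for K3 surfaces whose transcendental Hodge structure has rank three over its totally real endomorphism field. For these, the known bounds saved only a power of $\log x$.
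\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
Let $E/\BQ$ be an elliptic curve without complex multiplication. Lang and Trotter \cite{LT} predict that the number of its supersingular primes up to $x$ has order $\sqrt x/\log x$. There are two basic unconditional results in this direction.
\begin{enumerate}
\item There are infinitely many supersingular primes (Elkies \cite{El87}).
\item Their number up to $x$ is $O(x^{3/4})$ (Elkies and Murty, cf.\ \cite{El91}).
\end{enumerate}
Both statements make sense for a point of any Shimura curve. The first has been carried over to various Shimura curves by Baba--Granath \cite{BG}, Li--Mantovan--Pries--Tang \cite{LMPT} and Chen \cite{Che}; see also the recent preprint \cite{Inf}. The known upper bounds have remained much weaker than (2). They come from the effective Chebotarev theorem, in the manner of Serre \cite{Se}, and unconditionally they save only a power of $\log x$. We refer to Wang \cite{Wa} for abelian surfaces, and to Hui \cite{Hui} for general abelian varieties and K3 surfaces. In this paper we prove (2) for every Shimura curve.

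Let $F\subset\BR$ be a totally real number field. Let $B$ be a quaternion algebra over $F$ that is split at the given real place and ramified at all other real places. Let $X/F$ be the Shimura curve of maximal level for $B^\times/F^\times$, cf.\ \S\ref{ss:tower}. Fix a finite morphism $f\colon X\to\BP^1_F$. For $P\in X(\ov F)$ put
\[
\delta(P)=[F(P):F],\qquad h(P)=\text{the absolute logarithmic Weil height of }f(P).
\]
Let $S(P)$ be the set of finite places $v$ of $F$, split in $B$, such that $P$ has supersingular reduction at \emph{some} place of $\ov F$ above $v$.

\begin{theorem}\label{thm main}
There is a constant $C$, depending only on $X$ and $f$, such that for every non-CM point $P\in X(\ov F)$ and every $x\geq2$,
\[
\#\{v\in S(P)\mid \N v\leq x\}\ \leq\ C\,\delta(P)^2\Bigl(1+\frac{h(P)}{\log x}\Bigr)\,x^{3/4}.
\]
\end{theorem}

The uniformity in $P$ gives a polynomial bound for the first ordinary place.

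\begin{corollary}\label{cor least}
For every non-CM point $P\in X(\ov F)$, there is a finite place $v\notin S(P)$, split in $B$, with
\[
\N v\ll_{X,f}\delta(P)^8\bigl(h(P)+\log2\delta(P)\bigr)^4.
\]
\end{corollary}

Now let $A$ be an abelian variety over a number field $K\subset\BC$. We say that $A$ \emph{has a Shimura curve factor} if its adjoint Mumford--Tate datum has a $\BQ$-simple factor with one-dimensional domain. Such a factor is the datum of $B^\times/F^\times$ for a pair $(F,B)$ as above, and $F\subset\BC$ is its reflex field. We recall the notion of a basic prime in \S\ref{s:AV}. Every supersingular prime is basic.

\begin{theorem}\label{thm AV}
Assume that $A/K$ has a Shimura curve factor whose reflex field is contained in $K$. Then $A$ has basic reduction at $O_{A,K}(x^{3/4})$ primes of $K$ of norm $\leq x$. In particular, the same bound holds for the supersingular primes.
\end{theorem}

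The condition on the reflex field can always be achieved by a finite extension of $K$. The theorem applies, for example, to the following abelian varieties.
\begin{itemize}
\item Mumford's fourfolds \cite{Mu}, which have $\End(A_\BC)=\BZ$. Here $F$ is a cubic field.
\item The non-CM Jacobians of the curves $y^5=u(u-1)(u-t)$ studied in \cite{LMPT}. Here $F=\BQ(\sqrt5)$.
\end{itemize}
The Kuga--Satake construction gives a further case.

\begin{corollary}\label{cor K3}
Let $Y$ be a K3 surface over a number field $K\subset\BC$. Assume that its transcendental Hodge structure has a totally real endomorphism field $F$ and has dimension $3$ over $F$. Embed $F$ into $\BC$ by its action on $H^{2,0}$, and assume $F\subset K$. Then $Y$ has supersingular reduction at $O_{Y,K}(x^{3/4})$ primes of $K$ of norm $\leq x$.
\end{corollary}

We do not improve the exponent $3/4$ for elliptic curves, and the method gives nothing for a generic point of a Shimura variety that has no one-dimensional factor.

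\subsection{Outline of the proof}
The argument in \cite{El91} has two ingredients. By a theorem of Kaneko \cite{Ka}, a supersingular elliptic curve over $\mathbb F_p$ admits complex multiplication by an order of discriminant $O(\sqrt p)$. Hence $p$ divides the value at $j(E)$ of one of few class polynomials, and these values are estimated by means of the $q$-expansion of $j$.

A general Shimura curve has no cusps, and its supersingular points need not be rational over the residue field of $v$. We therefore do not use CM points. Instead, we intersect the Galois orbit $Z$ of $P$ with its Hecke translates $T_\fkm Z$, and we compare the global intersection number with its local terms. Intersections with Hecke orbits were used by Charles \cite{Cha} to show that two elliptic curves become isogenous modulo infinitely many primes. Here they serve to bound the number of primes from above.

Part 1 treats the global side. Faltings' isogeny estimate shows that the points of $T_\fkm Z$ have height $O(\log\N\fkm)$. Consequently, the sum of the intersection numbers over $\N\fkm\leq T$ is $O(T^2\log T)$.

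Part 2 treats the local side. Let $v\in S(P)$ have norm $q$. The Hecke operators that carry the reduction of $P$ to its Frobenius conjugate come from the two-sided prime ideal above $v$ in a definite quaternion order. The elements of trace zero in this ideal form a ternary lattice of unusually small covolume. They produce $\gg T^{3/2}/\sqrt q$ intersections. Since $P$ is not CM, only $O(T^{1/2})$ of these can already occur in characteristic zero. The first term dominates as soon as $T$ is a large multiple of $\sqrt q$. This step replaces Kaneko's theorem. For elliptic curves, the existence of small isogenies to the Frobenius conjugate is the subject of work of Aubry--Oyono--Vincent \cite{AOV}.

In Part 3 we take $T\asymp\sqrt x$. The global sum is then $O(x\log x)$, and every supersingular place with $T<q\leq x$ contributes $\gg x^{1/4}\log x$. This proves Thm.~\ref{thm main}. The passage to abelian varieties is a comparison of slopes.

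\subsection{Notation}
\begin{itemize}
\item We write $d=[F:\BQ]$, and $\ov F$ for the algebraic closure of $F$ in $\BC$. A hat denotes $-\otimes_\BZ\wh\BZ$. A superscript $v$ means that the component at $v$ is omitted.
\item For a finite place $v$ of $F$, we denote by $\fkp_v$ its prime ideal and by $k_v$ its residue field, and we put $\N v=\#k_v$. We fix an embedding $\ov F\subset\ov F_v$. The inertia group is $I_v$, and the valuation of $\ov F_v$ is normalized by $\ord_v(F_v^\times)=\BZ$.
\item The letter $\fkm$ denotes a non-zero ideal of $O_F$. We put $\sigma(\fkm)=\sum_{\fka\mid\fkm}\N\fka$. Then $\sum_{\N\fkm\leq T}\sigma(\fkm)\ll T^2$.
\item Until the end of \S\ref{s:proof}, all constants $c_i$ and all implied constants depend only on $X$ and $f$.
\end{itemize}

\part{The global intersection number}

\section{Shimura curves}
This section collects the facts on Shimura curves that we use.

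\subsection{The tower}\label{ss:tower}
Let $G$ be the adjoint group over $\BQ$ with $G(\BQ)=B^\times/F^\times$. Put $\CH^\pm=\BC\smallsetminus\BR$, and let $\CH$ be the upper half plane. The Shimura curves $X_W$ of the datum $(G,\CH^\pm)$, for compact open $W\subset\wh B^\times/\wh F^\times$, have canonical models over $F$. Their projective limit $\bX$ satisfies
\[
\bX(\BC)=B^\times\bs\bigl(\CH^\pm\times\wh B^\times/\wh F^\times\bigr),
\]
and the right action of $\wh B^\times$ on $\bX$ is defined over $F$. Fix a maximal order $O_B$ and put $U=\wh O_B^\times$. Let $\ov U$ be the image of $U$ in $\wh B^\times/\wh F^\times$, and set $X=X_{\ov U}$. We also view $f$ and $h$ as functions on $\bX(\ov F)$. If $B=M_2(\BQ)$, we compactify the curves of finite level, but a ``point'' in characteristic zero is never a cusp.

A point $[z,t]$ is \emph{CM} if $z$ is fixed by a non-trivial element of $G(\BQ)$. The following is immediate from the description of $\bX(\BC)$.

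\begin{lemma}\label{lem free}
The stabilizer in $\wh B^\times$ of a non-CM point of $\bX$ is $\wh F^\times$.\qed
\end{lemma}

Thus a non-CM point $y\in\bX(\ov F)$ above $P\in X(\ov F)$ defines a homomorphism
\[
\rho_y\colon\Gal(\ov F/F(P))\longrightarrow\ov U,\qquad s(y)=y\,\rho_y(s).
\]
We write $\fkg_v(y)$ for the Lie algebra of $B_v^\times/F_v^\times$, with the adjoint Galois action through $\rho_y$.

\subsection{Reduction}
Let $v$ be a finite place that is split in $B$. Let $B'$ be the totally definite quaternion algebra over $F$ whose ramified finite places are $v$ and those of $B$. Let $O'_v$ be the maximal order of $B'_v$, and let $\Pi$ be a uniformizer of $O'_v$. We fix an identification $\wh B'^{\,v}=\wh B^v$.

\begin{theorem}[Carayol]\label{thm Carayol}
\leavevmode
\begin{enumerate}
\item For all sufficiently small $W^v$, the curve $X_{\ov U_vW^v}$ has a smooth proper model over $O_{F_v}$. These models form a projective system with an action of $\wh B^{v,\times}$. If $\bX_v$ denotes the limit of their sets of $\ov k_v$-points, then the reduction map
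\[
\red\colon\bX(\ov F)\longrightarrow\bX_v
\]
is invariant under $U_v$, and equivariant for $\wh B^{v,\times}$ and for $\Gal(\ov F_v/F_v)$.
\item The set of supersingular points of $\bX_v$ is $\wh B^{v,\times}$-equivariantly identified with
\[
B'^\times\bs\wh B'^\times/\wh F^\times O_v'^\times.
\]
The Frobenius of $k_v$ acts on it by $[t]\mapsto[t\Pi]$.
\item Let $y\in\bX(\ov F)$ be a non-CM point whose reduction is not supersingular. Then an open subgroup of $I_v$ acts on some $F_v$-line of $\fkg_v(y)$ by the Lubin--Tate character.
\end{enumerate}
\end{theorem}

\begin{remark}
These results are proved for the group $B^\times$ in \cite[\S\S1, 6, 10 and 11]{Car}; see also \cite[\S3]{CV}. We have divided by the center, which acts through a finite group at each finite level. In (2), the Frobenius acts by $\Pi$ or by $\Pi^{-1}$, depending on sign conventions, and the two agree modulo the center.

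Statement (3) rephrases the definition of a supersingular point. The model of the prime-to-$v$ tower for $B^\times$ carries a divisible $O_{F_v}$-module of dimension $1$ and height $2$, whose Tate module is the local system given by the level structures at $v$. A point is supersingular if this module is connected there. At any other point, the module is an extension of an \'etale module by a Lubin--Tate module. The homomorphisms from the quotient to the submodule then form the line in (3).

For $B=M_2(\BQ)$ the theorem is classical, cf.\ \cite{DR}. In that case the cusps of the special fiber count as not supersingular.
\end{remark}

\begin{lemma}\label{lem Sigma}
There is a finite set $\Sigma$ of finite places, containing those ramified in $B$, with the following property. If $v\notin\Sigma$ and $\red(y)=\red(y')$, then $f(y)$ and $f(y')$ have the same reduction in $\BP^1(\ov k_v)$.
\end{lemma}

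\begin{proof}
Fix a level $W_1=\prod_vW_{1,v}\subset\ov U$ such that all geometric components of $X_{W_1}$ have genus $\geq2$. Choose $\Sigma$ so large that, for $v\notin\Sigma$, we have $W_{1,v}=\ov U_v$ and the curve $X_{W_1}$ has a smooth proper model over $O_{F_v}$ to which $f$ extends. The special fiber of this model contains no rational curve. So, for small $W^v\subset W_1^v$, the map $X_{\ov U_vW^v}\to X_{W_1}$ extends to the smooth model of Thm.~\ref{thm Carayol}~(1). Hence $f$ extends to that model as well.
\end{proof}

\section{Heights of Hecke translates}
For an ideal $\fkm$, set
\[
C(\fkm)=\bigl\{g\in\wh O_B\cap\wh B^\times\bigm|\nrd(g)\wh O_F=\fkm\wh O_F\bigr\}\big/U.
\]
This is the set of integral right $O_B$-ideals of reduced norm $\fkm$, so $\#C(\fkm)\leq\sigma(\fkm)$.

\begin{proposition}\label{prop height}
For all $y\in\bX(\ov F)$ and $gU\in C(\fkm)$,
\[
h(yg)\ll h(y)+\log2\N\fkm.
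\]
\end{proposition}

\begin{proof}
We use Shimura's auxiliary family of abelian varieties, cf.\ \cite[\S6]{De71} and \cite[\S2]{Car}. Choose a CM quadratic extension $L/F$ and let $B$ act on $V=B\otimes_FL$ by left multiplication. There are a $B^1$-invariant symplectic form $\psi$ on the $\BQ$-vector space $V$ and a non-constant holomorphic family $(J_z)_{z\in\CH}$ of complex structures on $V_\BR$, polarized by $\psi$, such that
\begin{equation}\label{eq J}
bJ_zb^{-1}=J_{bz},\qquad b\in B_+^\times.
\end{equation}
Here $B^1$ and $B_+^\times$ are the groups of elements whose reduced norm is $1$, resp.\ totally positive. Choose a self-dual lattice $\Lambda\subset V$, and let $A_z=(V_\BR,J_z)/\Lambda$.

Let $t_1,\ldots,t_r$ represent $B_+^\times\bs\wh B^\times/U$. Choose a congruence subgroup $\Gamma\subset B^1$ so small that the family $(A_z)$, together with a theta structure, descends to $\Gamma\bs\CH$, and that each map $z\mapsto[z,t_i]$ induces a morphism $\Gamma\bs\CH\to X_{W_1}$. Here $W_1$ is as in the proof of Lem.~\ref{lem Sigma}. The curve $\Gamma\bs\CH$ and its moduli map are defined over $\ov\BQ$. The morphisms to $X_{W_1}$ are then also defined over $\ov\BQ$, because they are non-constant and their targets have genus $\geq2$.

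Let $h_{\rm Fal}$ be the stable Faltings height. Up to an error that is logarithmic in either height, $h_{\rm Fal}(A_z)$ is twice the Weil height of the theta null point of $A_z$, cf.\ \cite{Pa}. Moreover, any two Weil heights attached to non-constant morphisms from a curve to projective spaces are bounded linearly by each other. It follows that, for every $i$ and every algebraic point of $\Gamma\bs\CH$,
\begin{equation}\label{eq compare}
1+h([z,t_i])\asymp\max\{1,h_{\rm Fal}(A_z)\}.
\end{equation}

Now write $y=[z,t_iu]$ with $z\in\CH$ and $u\in U$. Write $t_iug=b^{-1}t_ju'$ with $b\in B_+^\times$ and $u'\in U$. Then $yg$ and $[bz,t_j]$ have the same image in $X$. The element $b^{-1}$ lies in $B\cap t_i\wh O_Bt_j^{-1}$, which is one of finitely many lattices. Hence $cb^{-1}\Lambda\subset\Lambda$ for a fixed positive integer $c$. By \eqref{eq J}, the element $cb^{-1}$ defines an isogeny $A_{bz}\to A_z$. Its degree is
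\[
\N_{F/\BQ}\bigl(\nrd(cb^{-1})\bigr)^4\ll(\N\fkm)^4.
\]
An isogeny changes $h_{\rm Fal}$ by at most half the logarithm of its degree, cf.\ \cite[Lem.~5]{Fa}. We conclude by applying \eqref{eq compare} to $z$ and to $bz$.
\end{proof}

\section{Intersection numbers}\label{s:int}
From now on, $P\in X(\ov F)$ is a non-CM point and $\delta=\delta(P)$. Let $Z\subset X(\ov F)$ be the orbit of $P$ under $\Gal(\ov F/F)$, and let $\wt Z\subset\bX(\ov F)$ be its preimage. Note that $v\in S(P)$ if and only if $\red(y)$ is supersingular for some $y\in\wt Z$.

Let $u\in U$ act on $\wt Z\times C(\fkm)$ by $(y,gU)\mapsto(yu,u^{-1}gU)$, and define
\[
\Omega_\fkm=\bigl((\wt Z\times C(\fkm))/U\bigr)\times Z.
\]
This is a $\Gal(\ov F/F)$-set with at most $\delta^2\sigma(\fkm)$ elements. It parametrizes the pairs formed by a point of $T_\fkm Z$ and a point of $Z$. We denote its elements by $[y,g,Q]$. The two maps
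\[
f_1,f_2\colon\Omega_\fkm\longrightarrow\BP^1(\ov F),\qquad f_1[y,g,Q]=f(yg),\quad f_2[y,g,Q]=f(Q)
\]
are Galois equivariant. Let $\Omega_\fkm^\circ$ be the Galois stable subset on which $f_1\neq f_2$.

For distinct points $a=(a_0:a_1)$ and $b=(b_0:b_1)$ of $\BP^1(\ov F_v)$, put
\[
\lambda_v(a,b)=\ord_v(a_0b_1-a_1b_0)-\min_i\ord_v(a_i)-\min_i\ord_v(b_i).
\]
This number is non-negative. It is positive exactly if $a$ and $b$ have the same reduction.

\begin{definition}
The local intersection number at a finite place $v$ is
\[
\Int_v(\fkm)=\sum_{\omega\in\Omega^\circ_\fkm}\lambda_v\bigl(f_1(\omega),f_2(\omega)\bigr).
\]
\end{definition}

\begin{proposition}\label{prop global}
For every $\fkm$,
\[
\sum_v\Int_v(\fkm)\log\N v\ll\delta^2\sigma(\fkm)\bigl(h(P)+\log2\N\fkm\bigr).
\]
\end{proposition}

\begin{proof}
Let $L/F$ be a finite Galois extension over which all values of $f_1$ and $f_2$ are rational. For a finite place $w$ of $L$, define $\lambda_w$ as above, using the valuation with $\ord_w(L^\times)=\BZ$. For distinct $a,b\in\BP^1(L)$, the product formula gives
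\[
\sum_{w\nmid\infty}\lambda_w(a,b)\log\N w\leq[L:\BQ]\bigl(h_{\rm Weil}(a)+h_{\rm Weil}(b)+\log2\bigr).
\]
We sum this over $\Omega_\fkm^\circ$. Since this set is Galois stable, the sum of the $\lambda_w$ equals $e(w/v)\Int_v(\fkm)$ for each $w\mid v$. Moreover $\sum_{w\mid v}e(w/v)\log\N w=[L:F]\log\N v$. Therefore
\[
\sum_v\Int_v(\fkm)\log\N v\leq d\sum_{[y,g,Q]\in\Omega_\fkm^\circ}\bigl(h(yg)+h(Q)+\log2\bigr).
\]
All points of $Z$ have height $h(P)$, so the claim follows from Prop.~\ref{prop height}.
\end{proof}

The points involved may be defined only over a ramified extension of $F_v$. For this reason we bound $\Int_v(\fkm)$ from below by counting inertia orbits.

\begin{lemma}\label{lem orbits}
The number $\Int_v(\fkm)$ is at least the number of $I_v$-orbits of elements $\omega\in\Omega^\circ_\fkm$ for which $f_1(\omega)$ and $f_2(\omega)$ have the same reduction.
\end{lemma}

\begin{proof}
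Suppose that the orbit of such an $\omega$ has $e$ elements. Then $f_1(\omega)$ and $f_2(\omega)$ are rational over an extension of degree $e$ of the maximal unramified extension of $F_v$. Hence $\lambda_v(f_1(\omega),f_2(\omega))$ is a positive element of $e^{-1}\BZ$. It is constant on the orbit, so the orbit contributes at least $1$.
\end{proof}

\part{The contribution of a supersingular place}

\section{The local lower bound}\label{s:local}

\subsection{Main result}
For $T\geq1$, we introduce the weight
\[
w_T(\fkm)=\begin{cases}(T/\N\fkm)^{1/4}&\text{if }\N\fkm\leq T,\\0&\text{otherwise.}\end{cases}
\]
Its purpose is to absorb the units of $F$, cf.\ Lem.~\ref{lem fibers}.

\begin{theorem}\label{thm local}
There are constants $c_1,c_2>0$ such that the following holds. Let $v\in S(P)\smallsetminus\Sigma$, let $q=\N v$, and let $1\leq T<q$. Then
\[
\sum_\fkm w_T(\fkm)\Int_v(\fkm)\ \geq\ c_1\frac{T^{3/2}}{\sqrt q}-c_2\,T^{1/2}.
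\]
\end{theorem}

The proof occupies the rest of this section. We fix $v$ and $T$ as in the theorem. We also fix $y\in\wt Z$ with supersingular reduction, and write $\red(y)=[t]$ with $t\in\wh B'^\times$. Let $\phi\in\Gal(\ov F_v/F_v)$ be a lift of Frobenius, and let $Q\in Z$ be the image of $\phi(y)$. Put $\wh O'=O'_v\times\wh O_B^{\,v}$. Then
\[
R=B'\cap t\wh O't^{-1}
\]
is a maximal order of $B'$.

The adjoint representation embeds $B'^\times/F^\times$ into $\mathrm{GL}_{3d}(\BQ)$. By Minkowski's theorem, its finite subgroups therefore have order at most some $c_0$ that depends only on $d$. Since $B'$ is totally definite, this bound applies to the group
\begin{equation}\label{eq Delta}
\Delta=\bigl(B'^\times\cap t\,\wh F^\times\wh O'^\times\,t^{-1}\bigr)\big/F^\times.
\end{equation}
In particular, $R$ has at most $2c_0$ elements of reduced norm $1$.

\subsection{A ternary lattice}
Let $\fkP\subset R$ be the two-sided prime ideal above $v$. Consider the lattice $M$ and its finite subset $M_T$ given by
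\begin{align*}
M&=\{\gamma\in\fkP\mid\trd\gamma=0\},\\
M_T&=\{0\neq\gamma\in M\mid\tau(\nrd\gamma)\leq(qT)^{1/d}\text{ for all }\tau\colon F\to\BR\}.
\end{align*}

\begin{lemma}\label{lem count}
We have $1+\#M_T\gg T^{3/2}/\sqrt q$.
\end{lemma}

\begin{proof}
Endow $B'\otimes_\BQ\BR$ with the positive definite form $\sum_\tau\tau\circ\nrd$. The reduced discriminant of $R$ is $\fkp_v$ times that of $O_B$, so $R$ has covolume $\asymp q$. Let $R^0\subset R$ be the sublattice of trace zero. We have $2R\subset O_F\oplus R^0\subset R$, and the sum is orthogonal. Thus $R^0$ has covolume $\asymp q$ in its real span, which has dimension $3d$.

The quotient $R/\fkP$ is the quadratic extension of $k_v$. The image of $R^0$ in it lies in the kernel of the trace, which has $q$ elements. Hence $[R^0:M]\leq q$, and $M$ has covolume $\ll q^2$.

The inequalities that define $M_T$ describe a product $D$ of $d$ three-dimensional balls of radius $(qT)^{1/2d}$. Its volume is $\asymp(qT)^{3/2}$. By averaging, some translate of $\frac12D$ contains $\gg(qT)^{3/2}/q^2$ points of $M$. Subtracting one of them from all of them gives as many points of $M\cap D=M_T\cup\{0\}$.
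\end{proof}

For $\gamma\in M_T$, define an integral ideal $\fkm_\gamma$ by
\[
\nrd(\gamma)O_F=\fkp_v\fkm_\gamma.
\]
Then $\N\fkm_\gamma\leq T<q$. So $\fkm_\gamma$ is prime to $v$, and $\gamma$ is a uniformizer of $O'_v$. Let $g_\gamma\in\wh B^\times$ be the element that is equal to $1$ at $v$ and to $t^{-1}\gamma t$ away from $v$. By the definition of $R$, we have $g_\gamma U\in C(\fkm_\gamma)$.

\begin{lemma}\label{lem congruence}
For every $\gamma\in M_T$, the points $f(yg_\gamma)$ and $f(Q)$ have the same reduction.
\end{lemma}

\begin{proof}
We have $\gamma t=tg_\gamma\cdot(t_v^{-1}\gamma t_v)$, and the last factor is a uniformizer of $O'_v$. Hence $[t]=[tg_\gamma\Pi]$. Right multiplication by $\Pi$ is an involution of the supersingular set, so $[tg_\gamma]=[t\Pi]$. By Thm.~\ref{thm Carayol} (1) and (2), this says that $\red(yg_\gamma)=\red(\phi(y))$. Now apply Lem.~\ref{lem Sigma}.
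\end{proof}

\subsection{Multiplicities}
Three things prevent the elements of $M_T$ from contributing $1$ each. Several of them may define the same coset $g_\gamma U$. The congruence in Lem.~\ref{lem congruence} may be an equality. Finally, several cosets may define elements of the same inertia orbit. The next three lemmas bound these effects.

\begin{lemma}\label{lem fibers}
Let $gU\in C(\fkm)$. The number of $\gamma\in M_T$ with $g_\gamma U=gU$ is $\ll w_T(\fkm)$.
\end{lemma}

\begin{proof}
Every such $\gamma$ has $\fkm_\gamma=\fkm$, so we may assume $\N\fkm\leq T$. The element $\nu=\nrd\gamma$ is a totally positive generator of $\fkp_v\fkm$. Consider the vector
\[
\Bigl(\log\frac{(qT)^{1/d}}{\tau(\nu)}\Bigr)_\tau\in\BR^d.
\]
It determines $\nu$. Its coordinates are non-negative and have sum $\log(T/\N\fkm)$. It lies in a fixed translate of the logarithmic unit lattice of $F$. So the number of possible $\nu$ is
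\[
\ll\bigl(1+\log(T/\N\fkm)\bigr)^{d-1}\ll w_T(\fkm).
\]
If $g_\gamma U=g_{\gamma'}U$, then $\gamma^{-1}\gamma'$ is a unit of $R$ at every place different from $v$. It is also a unit at $v$, where $\gamma$ and $\gamma'$ are uniformizers. Hence each $\nu$ arises from at most $2c_0$ elements $\gamma$.
\end{proof}

We call $\gamma\in M_T$ \emph{improper} if $f(yg_\gamma)=f(Q)$, and \emph{proper} otherwise. The next lemma is where we need $P$ to be non-CM.

\begin{lemma}\label{lem improper}
The number of improper elements of $M_T$ is $\ll T^{1/2}$.
\end{lemma}

\begin{proof}
If $\gamma$ is improper, then the image of $yg_\gamma$ in $X$ lies in the fiber $f^{-1}(f(Q))$, which has at most $\deg f$ points. By Lem.~\ref{lem free}, the points $yg$ and $yg'$ have the same image in $X$ only if $g'\in\wh F^\times gU$. So the cosets $g_\gamma U$ with $\gamma$ improper lie in at most $\deg f$ orbits of $\wh F^\times$.

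Multiplication by an idele with ideal $\fka$ multiplies the norm of a coset by $\fka^2$, and it fixes the coset if $\fka=O_F$. Within one orbit, an integral coset is therefore determined by its norm $\fkm$. Moreover, all these norms have the form $\fks\fkb^2$, with $\fkb$ integral and with a fixed squarefree ideal $\fks$. Put $T'=T/\N\fks$. By Lem.~\ref{lem fibers}, the orbit accounts for
\[
\ll\sum_{\N\fkb\leq\sqrt{T'}}\Bigl(\frac{T'}{(\N\fkb)^2}\Bigr)^{1/4}\ll\sqrt{T'}\leq\sqrt T
\]
elements of $M_T$.
\end{proof}

\begin{lemma}\label{lem inertia}
Let $\fkm$ be prime to $v$. Then an $I_v$-orbit in $\Omega_\fkm$ contains $[y,g,Q]$ for at most $c_0$ cosets $gU\in C(\fkm)$.
\end{lemma}

\begin{proof}
We may represent all cosets by elements with trivial component at $v$. Suppose that $s\in I_v$ maps $[y,g,Q]$ to $[y,g',Q]$. Then there is $u\in U$ with
\[
s(y)=yu,\qquad g'U=ugU=u^vgU.
\]
Inertia acts trivially on $\bX_v$, so $[t]=[tu^v]$. This means that $u^v$ agrees modulo the center with $(t^{-1}\beta t)^v$, for some $\beta$ in the group $\Delta$ of \eqref{eq Delta}. The class of $u^v$ modulo the center determines $u^vgU$, because the central elements of $U$ act trivially on $C(\fkm)$. Thus there are at most $\#\Delta\leq c_0$ possibilities for $g'U$.
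\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm local}]
Let $n(\fkm)$ be the number of cosets in $C(\fkm)$ of the form $g_\gamma U$ with $\gamma\in M_T$ proper. For such a coset, the element $[y,g_\gamma,Q]$ lies in $\Omega^\circ_\fkm$. By Lem.~\ref{lem congruence}, its images under $f_1$ and $f_2$ have the same reduction. So Lem.~\ref{lem orbits} and Lem.~\ref{lem inertia} give
\[
n(\fkm)\leq c_0\Int_v(\fkm).
\]
On the other hand, Lem.~\ref{lem count}, Lem.~\ref{lem fibers} and Lem.~\ref{lem improper} give
\[
\frac{T^{3/2}}{\sqrt q}\ \ll\ 1+\#M_T\ \ll\ T^{1/2}+\sum_\fkm w_T(\fkm)\,n(\fkm).
\]
The theorem follows by combining the two inequalities.
\end{proof}

\part{Application to supersingular primes}

\section{Proof of the main theorem}\label{s:proof}

\begin{proof}[Proof of Thm.~\ref{thm main}]
Put $\kappa=\max\{1,2c_2/c_1\}$ and $T=\kappa\sqrt x$. There are $O(\sqrt x)$ places that lie in $\Sigma$ or have norm at most $T$. So it suffices to bound the cardinality of
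\[
S'=\{v\in S(P)\smallsetminus\Sigma\mid T<\N v\leq x\}.
\]
For $v\in S'$ we have $c_1T/\sqrt{\N v}\geq2c_2$ and $\log\N v\geq\frac12\log x$. Hence Thm.~\ref{thm local} gives
\[
\sum_\fkm w_T(\fkm)\Int_v(\fkm)\log\N v\ \gg\ x^{1/4}\log x.
\]
We sum this over $S'$. All other local intersection numbers are non-negative, so Prop.~\ref{prop global} yields
\[
\#S'\cdot x^{1/4}\log x\ \ll\ \delta^2\bigl(h(P)+\log x\bigr)\sum_\fkm w_T(\fkm)\sigma(\fkm).
\]
By partial summation, the last sum is $\ll T^2\ll x$. Dividing by $x^{1/4}\log x$ completes the proof.
\end{proof}

\begin{proof}[Proof of Cor.~\ref{cor least}]
For large $x$, there are $\gg x/\log x$ places of norm $\leq x$ that are split in $B$. By Thm.~\ref{thm main}, one of them lies outside $S(P)$ as soon as
\begin{equation}\label{eq least}
x^{1/4}\geq c_3\,\delta^2\bigl(h(P)+\log x\bigr)
\end{equation}
for a suitable constant $c_3$. Put $\eta=h(P)+\log2\delta$ and $x=(c_4\delta^2\eta)^4$ with $c_4\geq3$. Then $h(P)+\log x\ll\eta\log c_4$ with an absolute implied constant. So \eqref{eq least} holds if $c_4$ is large enough.
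\end{proof}

\section{Abelian varieties and K3 surfaces}\label{s:AV}
Let $A$ be an abelian variety over a number field $K\subset\BC$, and let $(H,D_H)$ be its Mumford--Tate datum. An open subgroup of $\Gal(\ov\BQ/K)$ acts on the rational Tate module $V_p(A)$ through $H(\BQ_p)$. It therefore preserves the subspace
\[
\Lie(H)_{\BQ_p}\subset\End(V_p(A)).
\]
At a place above $p$ of good reduction, this subrepresentation is crystalline. The place is called \emph{basic} if all slopes of the associated isocrystal are zero, that is, if the Newton cocharacter is central in $H$. At a supersingular place the isocrystal of $A$ has only one slope, so such a place is basic.

Assume that $A$ has a Shimura curve factor. It is given by a morphism of Shimura data $(H,D_H)\to(G,\CH^\pm)$ with $H\to G$ surjective. The Hodge structure of $A$ defines an algebraic point $[h_A,1]$ of the Shimura variety of $(H,D_H)$ at infinite level. Let $y\in\bX(\ov F)$ and $P\in X(\ov F)$ be its images. They are not CM, since otherwise the image of $H$ in $G$ would be a torus.

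\begin{lemma}\label{lem basic}
Let $v$ be a finite place of $F$ that is split in $B$. If $A$ has basic reduction at a place of $\ov\BQ$ above $v$, then $v\in S(P)$.
\end{lemma}

\begin{proof}
The set $S(P)$ does not depend on the embedding $\ov F\subset\ov F_v$, so we may assume that this embedding induces the given place. Let $p$ be the residue characteristic.

An open subgroup of the Galois group acts on $[h_A,1]$ through its representation on the Tate modules of $A$. This follows from the moduli interpretation of the Siegel Shimura variety, cf.\ \cite[\S4]{CM}. By the functoriality of canonical models, $\rho_y$ agrees on an open subgroup with the composite of that representation and $H\to G$. So $\fkg_v(y)$ is a quotient of $\Lie(H)_{\BQ_p}$. Restricted to a small open subgroup of $I_v$, it is therefore crystalline with all slopes zero. The same then holds for its subrepresentations and for their exterior powers over $\BQ_p$.

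Suppose that $\red(y)$ is not supersingular, and consider the line of Thm.~\ref{thm Carayol}~(3). Its top exterior power over $\BQ_p$ is the norm of the Lubin--Tate character. On inertia, this norm is the cyclotomic character, whose slope is not zero. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm AV}]
Let $\fkp$ be a basic prime of $K$ of norm $\leq x$. Since $F\subset K$, it lies above a place $v$ of $F$ with $\N v\leq x$. By Lem.~\ref{lem basic}, either $v$ is ramified in $B$ or $v\in S(P)$. There are at most $[K:F]$ primes above each $v$, so the bound follows from Thm.~\ref{thm main}.
\end{proof}

\begin{proof}[Proof of Cor.~\ref{cor K3}]
Let $V\subset H^2(Y(\BC),\BQ(1))$ be the transcendental Hodge structure. By Zarhin \cite{Za}, its Mumford--Tate group is the restriction of scalars of the special orthogonal group of the ternary quadratic space $V$ over $F$. This space is indefinite exactly at the given embedding of $F$. So the Mumford--Tate datum is $(G,\CH^\pm)$, where $B$ is the even Clifford algebra of $V$ over $F$.

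Let $A$ be the Kuga--Satake variety of $Y$, and let $H$ be its Mumford--Tate group. The adjoint group of $H$ is $G$. Over a finite extension of $K$, the variety $A$ is defined and the Kuga--Satake correspondence is Galois equivariant, cf.\ \cite{De72,An}. Hence $\Lie(H)_{\BQ_p}$ is the sum of a trivial representation and a subrepresentation of $\End(V_{\BQ_p})$. It follows that $A$ is basic at every place of $\ov\BQ$ where $A$ has good reduction and $Y$ is supersingular. By Lem.~\ref{lem basic}, all but finitely many supersingular primes of $Y$ lie above $S(P)$. We conclude as in the proof of Thm.~\ref{thm AV}.
\end{proof}

\end{document}
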